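\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\fs}{\omega_{\mathrm{FS}}}
\newcommand{\sysh}{\operatorname{sys}^{\operatorname{hol}}_2}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
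\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The holomorphic 2-systole on complete K\"ahler manifolds]
{The holomorphic 2-systole on complete K\"ahler manifolds with positive scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(X^n,\omega)$ be a complete K\"ahler manifold with scalar curvature $S(\omega)\ge\sigma>0$. Assume that $\omega$ is polarizable, which holds for instance if its class is rational or zero. We prove that every point of $X$ lies on a proper punctured rational curve of area at most $2\pi n(n+1)/\sigma$. The constant is sharp, and is needed only for the Fubini--Study metric on $\PP^n$. Nothing is assumed about the Ricci curvature, the injectivity radius, the volume growth or the ends of $X$. The proof runs the theory of algebraically integrable foliations over a field of meromorphic functions on $X$, with intersection numbers replaced by heights defined by the resolvent of the Laplacian.
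\end{abstract}
\maketitle

\section{Introduction}

A positive lower bound for the scalar curvature is expected to force the presence of surfaces of small area. In dimension three, Bray--Brendle--Neves \cite{BBN} made this precise with a sharp bound for the least area of an essential sphere. In higher dimensions, Dirac operators give bounds for the stable $2$-systole of certain closed manifolds \cite{Str,CHZ}.

For K\"ahler metrics the small surfaces can be taken holomorphic. Write $S(\omega)$ for the Chern scalar curvature, which is half the Riemannian one, and $\sysh(\omega)$ for the infimum of the areas of closed analytic curves in $X$. A compact K\"ahler manifold of positive scalar curvature (PSC) has no pluricanonical forms, by Yau \cite{Yau}. It is therefore covered by rational curves; see \cite{BDPP,HW} for the projective case and \cite{Ou} for the general one. Sha \cite{Sha} proved that $\min_XS(\omega)\cdot\sysh(\omega)\le12\pi$ on compact surfaces. Tsiamis \cite{Tsi} obtained the sharp constant $2\pi n(n+1)$ in every dimension $n$, and Sha--Wang \cite{SW} related the systole to the rational dimension.

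These K\"ahler results concern compact manifolds. They use the Chern--Weil formula to turn curvature into an intersection number, and then apply birational geometry to $X$. Neither step is available on a complete manifold, and there the conclusion itself must change: $\CC^n$ has no compact curves, yet for $n\ge2$ it carries complete K\"ahler metrics of uniformly positive scalar curvature (Example~\ref{ex:Cn}). We show that uniruledness, the sharp constant and the rigidity all survive once the curves are allowed to have punctures.

\begin{definition}
A \emph{punctured rational curve} in $X$ is a nonconstant proper holomorphic map $\gamma\colon\PP^1\setminus E\to X$, where $E$ is a compact polar set, possibly empty. Its area is $\int\gamma^*\omega$.

We call $(X,\omega)$ \emph{polarizable} if, for every $\delta>0$, there are $c>0$ and a Hermitian holomorphic line bundle on the universal cover whose curvature $\theta$ satisfies $(1-\delta)c\,\omega\le\theta\le c\,\omega$.
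\end{definition}

A closed real $(1,1)$-form with periods in $2\pi\ZZ$ is a curvature form. Hence $(X,\omega)$ is polarizable if the periods of $\omega$ on $\pi_2(X)$ form a discrete group, for example if $[\omega]$ is rational or zero. It is also polarizable if $[\omega]$ is a real linear combination of Chern classes of line bundles with bounded curvature. This covers compact manifolds with $h^{2,0}=0$, and so all compact PSC K\"ahler surfaces.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a connected, complete, polarizable K\"ahler manifold of dimension $n$ with $\inf_XS(\omega)>0$. Then every point of $X$ lies on a punctured rational curve $\gamma$ with
\[
\inf_XS(\omega)\cdot\Area(\gamma)\le2\pi n(n+1).
\]
The curve can be chosen so that the inequality is strict, unless $X\cong\PP^n$ and $\omega$ is a multiple of the Fubini--Study metric. In particular
\[
\inf_XS(\omega)\cdot\sysh(\omega)\le2\pi n(n+1),
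\]
with equality exactly in that case.
\end{theorem}

The constant drops when the manifold is large.

\begin{theorem}\label{thm:infinite}
In the situation of Theorem~\ref{thm:main}, suppose that the universal cover of $X$ has infinite volume. Then every point lies on a punctured rational curve $\gamma$ with
\[
\inf_XS(\omega)\cdot\Area(\gamma)\le2\pi n^2.
\]
Consequently, if $\inf_XS(\omega)\cdot\sysh(\omega)>2\pi n^2$, then $X$ has finite volume and finite fundamental group.
\end{theorem}

We do not know whether polarizability can be omitted when $X$ is noncompact. We also do not claim that Theorem~\ref{thm:infinite} is sharp; the product $\PP^{n-1}\times\CC$ shows that the best constant there is at least $2\pi n(n-1)$.

\subsection*{Idea of the proof}
We average over $X$ against the kernels $\nu_\lambda$ of the resolvent of the Laplacian and let $\lambda\to0$. The meromorphic functions of bounded average energy form a field $\KK$. It contains the ratios of $L^2$ holomorphic sections and is closed under differentiation, but it need not have finite transcendence degree. Averaging defines a movable curve class on every projective manifold whose function field lies in $\KK$. The scalar curvature bound then says that the tangent bundle of $X$, seen on any such manifold, has positive degree. This is our substitute for the Chern--Weil formula.

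Next we show that the positive part of the tangent bundle is a foliation with algebraic leaves. It therefore comes from a fibration of a single projective manifold. There bend-and-break produces rational curves in the fibres, and we pull these back to $X$.

Several of these ideas are borrowed. The passage from Nevanlinna theory to a curve class, and the tautological inequality, are due to McQuillan \cite{McQ} for entire curves. Atsuji \cite{Ats} and Dong \cite{Don} developed Nevanlinna theory by heat diffusion on stochastically complete K\"ahler manifolds. Here we have to prove conservation of mass, and we deduce it from the existence of one $L^2$ section. The algebraicity argument follows Bogomolov--McQuillan \cite{BMc}, Bost \cite{Bos} and Campana--P\u aun \cite{CP}. The use of $L^2$ sections to build function fields is familiar from compactification theorems such as \cite{MZ}.

\subsection*{Why the complete setting is different}
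One cannot reduce Theorem~\ref{thm:main} to the compact case by compactifying $X$. The product of a small round $\PP^1$ with any complete hyperbolic surface satisfies the hypotheses, and it may have infinite topological type and exponential volume growth. Uniform positivity is also needed, since a paraboloid has $S>0$ and infinite area.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects the results we quote, a compactness lemma and an example. Section~\ref{sec:heights} constructs the heights and the field $\KK$. Section~\ref{sec:fibration} produces the algebraic fibration. Section~\ref{sec:proof} proves the two theorems, ending with the equality case.

\section{Preliminaries}\label{sec:prelim}

We put $S(\omega)=\tr_\omega\ric(\omega)$ and $\Delta u=\tr_\omega\ddbar u$. Integrals over $X$ are taken with respect to the Riemannian volume, and gradients are normalized by $\int u\Delta v=-\int\langle\nabla u,\nabla v\rangle$. The curvature $\theta$ of a Hermitian line bundle represents $2\pi c_1$, so that $\ddbar\log|s|^2\ge-\theta$ for holomorphic sections $s\ne0$. The canonical bundle $K_X$ has curvature $-\ric(\omega)$. The form $\fs$ is the curvature of $\cO(1)$; thus lines have area $2\pi$, and $S(\fs)=n(n+1)$ on $\PP^n$.

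A \emph{fibration} is a surjective morphism $f\colon Y\to Z$ of projective manifolds with connected fibres $Y_z$. We write $\cF=\ker df\subset T_Y$ and $K_\cF=\det\cF^*$. We use four results from algebraic geometry.

\begin{enumerate}[(A)]
\item \cite[Theorem~4.2]{GKP} Let $\alpha$ be a real curve class on a projective manifold which is \emph{movable}, that is, nonnegative on effective divisors. Then the minimal $\alpha$-slope of a tensor product of vector bundles is the sum of the minimal $\alpha$-slopes of the factors.
\item \cite[Proposition~4.1]{Dru} Let $f$ be a fibration and $\Lambda$ an effective $\QQ$-divisor on $Y$. Suppose that, for general $z$, the pair $(Y_z,\Lambda|_{Y_z})$ is log canonical and $\kappa(K_{Y_z}+\Lambda|_{Y_z})\ge0$. Then $K_\cF+\Lambda$ is pseudoeffective.
\item \cite{JLR} Let $H$ be nef on a projective manifold $V$ of dimension $r$, and let $C_0$ be a curve with $K_V\cdot C_0<0$. Then every point of $C_0$ lies on a rational curve $C$ with $H\cdot C\le(r+1)\,(H\cdot C_0)/(-K_V\cdot C_0)$.
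\item \cite[Theorem~2.1]{AK} After birational modifications of $Y$ and $Z$, which keep them smooth and projective, a fibration becomes toroidal. In particular there are then simple normal crossing divisors $B_Z$ and $B_Y\supset f^{-1}(B_Z)$ such that $df\colon T_Y(-\log B_Y)\to f^*T_Z(-\log B_Z)$ is surjective.
\end{enumerate}

\begin{lemma}\label{lem:mori}
Let $f\colon Y\to Z$ be a fibration of relative dimension $r\ge1$, let $H$ be nef on $Y$, and let $t>0$. If $K_\cF+tH$ is not pseudoeffective, then a very general point of $Y$ lies on a rational curve $C$, contained in a fibre, with $H\cdot C\le(r+1)/t$.
\end{lemma}

\begin{proof}
Adding a small ample $\QQ$-divisor, we may assume that $H$ is ample. Choose a rational $t'>t$ such that $K_\cF+t'H$ is not pseudoeffective. Apply (B) to a general $\Lambda\sim_\QQ t'H$. By semicontinuity, no multiple of $K_{Y_z}+t'H$ has a section when $z$ is very general, so $K_{Y_z}+tH$ is not pseudoeffective. By \cite{BDPP}, it is negative on a covering family of curves in $Y_z$. Now (C) gives the required curve through a general point of $Y_z$. Since the degrees are bounded, specialization gives one through every point of $Y_z$.
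\end{proof}

In the next two lemmas $X$ is complete, $x\in X$ is fixed, and $B_R=B(x,R)$.

\begin{lemma}\label{lem:embed}
Let $X$ be simply connected and polarizable, and let $\varepsilon\in(0,1)$ and $R>0$. There are a real number $k>0$, a Hermitian line bundle $L$ with curvature at most $k\omega$, and nonzero $L^2$ holomorphic sections $s_0,\dots,s_N$ of $K_X\otimes L$ with the following property. The map $\Phi=[s_0:\dots:s_N]$ is an injective holomorphic immersion on $B_R$, and
\begin{equation}\label{eq:embed}
\Phi^*\fs\ge(1-\varepsilon)k\,\omega\qquad\text{on }B_R.
\end{equation}
\end{lemma}

\begin{proof}
Take $L_0$ with curvature $(1-\varepsilon/2)c\,\omega\le\theta\le c\,\omega$, and put $L=L_0^p$ and $k=pc$. For large $p$, the $L^2$ estimates on complete K\"ahler manifolds \cite{Dem} show that the $L^2$ sections of $K_X\otimes L$ separate points and tangent vectors on $\overline{B_R}$. By \cite[Theorem~6.1.1]{MM}, their Bergman function equals $p^n(b+O(1/p))$ in $C^2(\overline{B_R})$, where $b$ is smooth and positive. No Ricci bound is needed in either result, because of the twist by $K_X$. Since
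\[
\Phi^*\fs=p\theta-\ric(\omega)+\ddbar\log\textstyle\sum_i|s_i|^2,
\]
it suffices to take $p$ large and then enough members of an orthonormal basis.
\end{proof}

A \emph{planar curve} in an open set $U$ is a closed irreducible analytic curve in $U$ whose normalization is a domain in $\PP^1$.

\begin{lemma}\label{lem:limit}
Let $\Gamma_j$ be planar curves in $B_{R_j}$, where $R_j\to\infty$. Suppose that $d(x,\Gamma_j)\to0$ and $\liminf\Area(\Gamma_j)\le a<\infty$. Then $x$ lies on a punctured rational curve of area at most $a$.
\end{lemma}

\begin{proof}
By Bishop's theorem \cite{Bis}, a subsequence converges, as currents and locally as sets, to a holomorphic $1$-chain of mass at most $a$. Its support $\Gamma$ contains $x$. Let $\Sigma$ be the normalization of a component through $x$.

Suppose that $\Sigma$ has positive genus. Then it carries closed $1$-forms $\xi,\eta$ with $\int_\Sigma\xi\wedge\eta=1$, compactly supported in the regular part of $\Gamma$. Using a tubular neighbourhood, extend them to compactly supported forms on $X$ which are closed near $\Gamma$ and vanish near its other components. For large $j$ they restrict to closed compactly supported forms on the normalization of $\Gamma_j$. That surface is planar, so $\int_{\Gamma_j}\xi\wedge\eta=0$. But these integrals converge to the multiplicity of the chosen component, a contradiction.

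By Koebe's theorem, $\Sigma=\PP^1\setminus E$ with $E$ compact. The functions $\min\{1,(2-d(x,\cdot)/R)^+\}$ have compact support on $\Sigma$, increase to $1$, and have Dirichlet integral $O(a/R^2)$. Hence $E$ is polar.
\end{proof}

A punctured rational curve of finite area in the universal cover projects to one of the same area in $X$. Only properness needs checking. By Lelong's lower bound for area, the curve meets only finitely many lifts of a given small ball, and properness follows. It therefore suffices to prove the theorems for simply connected $X$. This includes the equality case, because every automorphism of $\PP^n$ has a fixed point.

\begin{example}\label{ex:Cn}
On $\CC^n$, $n\ge2$, consider $\omega=\ddbar\,\phi(\log|z|^2)$, where $\tau=\phi'$ ranges over $(0,1)$ and
\[
\phi''=\Theta(\tau),\qquad\Theta(\tau)=\frac{\delta\tau(1-\tau)^2}{\delta+\tau},\qquad0<\delta<1.
\]
The metric is smooth at the origin because $\Theta'(0)=1$, and complete because $\Theta$ has a double zero at $1$. We have $\Theta/\tau\le1-\tau$, $\Theta'\le1-\tau$ and $\Theta''\le2\delta$. Hence
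\[
S(\omega)=\frac{n(n-1)}{\tau}-\frac{(\tau^{n-1}\Theta)''}{\tau^{n-1}}\ge n(n-1)-2\delta>0.
\]
The form $\omega$ is exact, so Theorem~\ref{thm:main} applies, and here punctures are unavoidable. The lines through the origin have area $2\pi$.
\end{example}

\section{Heights on complete K\"ahler manifolds}\label{sec:heights}

From now on $X$ is complete, simply connected and polarizable. We scale the metric so that
\[
\inf_XS(\omega)=1.
\]

\subsection{A Jensen inequality}
Fix a smooth function $\nu_0\ge0$ with compact support and $\int\nu_0=1$. For $0<\lambda\le1$ put $\nu_\lambda=\lambda(\lambda-\Delta)^{-1}\nu_0$. By the standard properties of the resolvent, $\nu_\lambda$ is smooth, lies in $W^{1,2}(X)$, and satisfies
\begin{equation}\label{eq:nu}
\Delta\nu_\lambda=\lambda(\nu_\lambda-\nu_0),\qquad0<\nu_\lambda\le\sup\nu_0,\qquad\int\nu_\lambda\le1.
\end{equation}
On a general complete manifold, mass can be lost at infinity. The next lemma excludes this.

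\begin{lemma}\label{lem:fisher}
We have $\int|\nabla\nu_\lambda|^2/\nu_\lambda<\infty$ and $\int\nu_\lambda=1$.
\end{lemma}

\begin{proof}
Write $\nu=\nu_\lambda$. Let $\rho=|s_0|^2\in L^1(X)$, with $s_0$ as in Lemma~\ref{lem:embed}. Then $\Delta\log\rho\ge-c$ with $c=nk$. For $0<\delta<1$ put
\[
w=\log(1+\rho/\delta),\qquad v=\log(1+\nu/\delta).
\]
We have $w^2\le\rho/\delta$ and $\Delta w\ge-c\rho/(\delta+\rho)\ge-c\min\{1,w\}$. By completeness and the Caccioppoli inequality, $w\in W^{1,2}(X)$. Clearly $v\in W^{1,2}(X)$ as well. Integration by parts gives
\[
\lambda\int w(\nu-\nu_0)=-\int\langle\nabla w,\nabla\nu\rangle\ge-c,\qquad
\int\frac{|\nabla\nu|^2}{\delta+\nu}=-\lambda\int v(\nu-\nu_0).
\]
Since $w-v\le\rho/(\delta+\nu)$ and $v-w\le\log((1+\nu)/\rho)$, it follows that
\[
\int\frac{|\nabla\nu|^2}{\delta+\nu}\le c+\lambda\int(w-v)(\nu-\nu_0)\le c+\lambda\int\rho+\lambda\int\nu_0\log\frac{1+\nu}{\rho}.
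\]
The right side is finite and independent of $\delta$, which proves the first claim. In particular $|\nabla\nu|\in L^1(X)$. Hence $\int\Delta\nu=0$ by completeness, and \eqref{eq:nu} gives $\int\nu=1$.
\end{proof}

\begin{lemma}\label{lem:jensen}
Let $A\subset X$ be an analytic set of codimension at least two. Let $u\in L^1_{\mathrm{loc}}(X)$ be quasi-plurisubharmonic on $X\setminus A$, with $u^+\in L^q(\nu_\lambda)$ for all $q<\infty$. Suppose that $\Delta u\ge h$ on $X\setminus A$, where $h\in L^1_{\mathrm{loc}}(X\setminus A)$ and $h^-\in L^1(\nu_\lambda)$. Then $u,h\in L^1(\nu_\lambda)$, and
\begin{equation}\label{eq:jensen}
\int h\,\nu_\lambda\le\lambda\int u\,(\nu_\lambda-\nu_0).
\end{equation}
Moreover, for every $c\in\RR$ the function $v=(u+c)^+$ satisfies
\begin{equation}\label{eq:energy}
\int\frac{|\nabla v|^2}{(1+v)^{3/2}}\,\nu_\lambda\le4\int h^-\nu_\lambda+4\lambda\int v\,\nu_\lambda.
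\end{equation}
\end{lemma}

\begin{proof}
Write $\nu=\nu_\lambda$. On $X\setminus A$ the function $v$ is locally bounded and locally in $W^{1,2}$, and $\Delta v\ge h\,1_{\{u>-c\}}$ by Kato's inequality. Since $X$ is complete and $A$ has real codimension at least four, there is a sequence of Lipschitz cutoffs $0\le\chi\le1$, compactly supported in $X\setminus A$, with $\chi\to1$ almost everywhere and $\int|\nabla\chi|^3\nu\to0$. H\"older's inequality and Lemma~\ref{lem:fisher} give
\begin{equation}\label{eq:errors}
\int(1+v)^2|\nabla\chi|^2\nu\to0,\qquad\int v\,|\nabla\chi||\nabla\nu|\to0.
\end{equation}

Put $\beta(v)=1-(1+v)^{-1/2}$ and $G(v)=\int_0^v\beta\le v$. Testing the inequality for $\Delta v$ with $\chi^2\beta(v)\nu$, we get
\[
\int\chi^2\beta'(v)|\nabla v|^2\nu\le\int h^-\nu+2\int\chi|\nabla\chi||\nabla v|\,\nu
+\int G(v)\bigl(\chi^2\Delta\nu+2\chi\langle\nabla\chi,\nabla\nu\rangle\bigr).
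\]
The middle term is at most half the left side plus $4\int(1+v)^{3/2}|\nabla\chi|^2\nu$. Since $\Delta\nu\le\lambda\nu$, the estimate \eqref{eq:energy} follows from \eqref{eq:errors}.

Testing with $\chi\nu$ instead, we get
\[
\int_{\{u>-c\}}\chi h\,\nu\le\int\chi v\,\Delta\nu+\int v\langle\nabla\chi,\nabla\nu\rangle-\int\langle\nabla\chi,\nabla v\rangle\,\nu.
\]
The last two terms tend to zero by \eqref{eq:energy} and \eqref{eq:errors}. As $\nu$ and $\nu_0$ have the same mass, we obtain
\[
\int_{\{u>-c\}}h\,\nu\le\lambda\int\max\{u,-c\}(\nu-\nu_0).
\]
Letting $c\to\infty$ proves the integrability of $u$ and $h$, and \eqref{eq:jensen}.
\end{proof}

\subsection{Meromorphic functions of finite height}
For a meromorphic map $\varphi\colon X\dashrightarrow Y$ to a projective manifold and a smooth real $(1,1)$-form $\theta$ on $Y$, put
\[
T_\lambda(\varphi,\theta)=\int\tr_\omega(\varphi^*\theta)\,\nu_\lambda.
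\]
We say that $\varphi$ has \emph{finite height} if, for a K\"ahler form $\theta$, this is finite for each $\lambda$ and stays bounded as $\lambda\to0$.

Call a function $w\ge0$ \emph{tempered} if $\log^+w\in L^q(\nu_\lambda)$ for all $q<\infty$ and all $\lambda$, and $\lambda\int(\log^+w)\,\nu_\lambda\to0$ as $\lambda\to0$. Sums, products and positive powers of tempered functions are tempered. By concavity of the logarithm, $w$ is tempered whenever $\int w\,\nu_\lambda$ is finite for each $\lambda$ and is $O(1/\lambda)$ as $\lambda\to0$. Thus $|d\varphi|$ is tempered if $\varphi$ has finite height, and so is the norm of an $L^2$ section.

The scalar curvature enters the heights through the following inequality.

\begin{lemma}\label{lem:height}
Let $\varphi\colon X\dashrightarrow Y$ have finite height, and let $M$ be a Hermitian line bundle on $Y$ with curvature $\theta$. Let $L$ be a Hermitian line bundle on $X$ with curvature at most $k\omega$, and let $m\ge0$ be an integer. Suppose that $s=(s_0,\dots,s_N)\ne0$ consists of holomorphic sections of $K_X^m\otimes L\otimes\varphi^*M$, defined outside an analytic set of codimension at least two, and that $|s|$ is tempered. Then $[s]\colon X\dashrightarrow\PP^N$ has finite height, and as $\lambda\to0$,
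\[
T_\lambda([s],\fs)+m\le nk+T_\lambda(\varphi,\theta)+o(1).
\]
\end{lemma}

\begin{proof}
In a rational trivialization of $M$, the sections extend meromorphically to $X$ by Levi's theorem. Hence $[s]$ is meromorphic and $u=\log|s|^2$ is locally integrable on $X$. The Poincar\'e--Lelong formula and $S(\omega)\ge1$ give
\[
\Delta u\ge\tr_\omega([s]^*\fs)+m-nk-\tr_\omega(\varphi^*\theta).
\]
Apply Lemma~\ref{lem:jensen}.
\end{proof}

Let $\KK$ be the set of meromorphic functions on $X$ which have finite height as maps to $\PP^1$. By Lemma~\ref{lem:height}, it contains the ratios of the sections in Lemma~\ref{lem:embed}. So we can fix $x_1,\dots,x_n\in\KK$ with $dx_1\wedge\dots\wedge dx_n\ne0$. Let $\cT$ be the $\KK$-span of the meromorphic vector fields $\partial/\partial x_1,\dots,\partial/\partial x_n$.

\begin{lemma}\label{lem:field}
\leavevmode
\begin{enumerate}[\normalfont(1)]
\item $\KK$ is a field, and $[1:g_1:\dots:g_N]$ has finite height for all $g_1,\dots,g_N\in\KK$.
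\item Every $D\in\cT$ maps $\KK$ to itself. In particular $\cT$ is closed under brackets.
\item For every nonzero $g\in\KK$, the function $|dg/g|$ is tempered.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $(g_1,\dots,g_N)$ to $(\PP^1)^N$ has finite height. Sums, products, quotients and $[1:g_1:\dots:g_N]$ are given by pull-backs of sections of line bundles on $(\PP^1)^N$. These have bounded norm, so Lemma~\ref{lem:height} applies with $m=0$ and $L$ trivial.

(2) Let $g\in\KK$ and $\varphi=(x_1,\dots,x_n,g)$. The function $\partial g/\partial x_1$ is the ratio of $dg\wedge dx_2\wedge\dots\wedge dx_n$ and $dx_1\wedge\dots\wedge dx_n$. Both are holomorphic sections of $K_X\otimes\varphi^*\cO(2,\dots,2)$, of norm at most $C|d\varphi|^n$. Apply Lemma~\ref{lem:height} with $m=1$. The other derivatives are treated in the same way.

(3) We follow the classical proof of the logarithmic derivative lemma, and may assume that $g$ is nonconstant. The nonpositive functions $-\log(1+|g|^{\pm2})$ have Laplacian at least $-\tr_\omega g^*\fs$. By Lemma~\ref{lem:jensen}, $\int\bigl|\log|g|\bigr|\,\nu_\lambda=O(1/\lambda)$. Hence $1+\log^2|g|$ is tempered. The form
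\[
\xi=\frac{\sqrt{-1}\,dz\wedge d\bar z}{|z|^2(1+\log^2|z|)}
\]
has finite mass on $\PP^1$. So $\xi=c\,\fs+\ddbar\psi$, where $\psi$ is quasi-plurisubharmonic and $-C(1+|\log|z||)\le\psi\le0$. Lemma~\ref{lem:jensen}, applied to $\psi\circ g$, shows that $\int\tr_\omega(g^*\xi)\,\nu_\lambda=O(1)$. Finally, $|dg/g|^2$ is a constant multiple of $\tr_\omega(g^*\xi)\,(1+\log^2|g|)$.
\end{proof}

\section{An algebraic fibration}\label{sec:fibration}

\subsection{Slopes over $\KK$}
A \emph{model} is a projective manifold $Y$ together with an embedding $\CC(Y)\subset\KK$ over $\CC$. Its dimension may exceed $n$. It determines a meromorphic map $\varphi_Y\colon X\dashrightarrow Y$ with Zariski dense image, which has finite height by Lemma~\ref{lem:field}. A model $Y'$ lies \emph{over} $Y$ if $\CC(Y)\subset\CC(Y')$ and the induced map $Y'\to Y$ is a morphism. Over any two models lies a third, and $\KK$ is the union of the fields $\CC(Y)$.

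Fix a nonprincipal ultrafilter on the sequence $\lambda=1/j$. For a line bundle $M$ on a model $Y$, with curvature $\theta$, let
\[
\deg M=\lim T_\lambda(\varphi_Y,\theta)
\]
be the limit along it. By Lemma~\ref{lem:height}, this is nonnegative, for any metric, if $M$ has a nonzero section. Applied to the trivial bundle with the metrics $e^{\pm\psi}$, this shows that $\deg M$ depends only on $c_1(M)$. Thus $\deg$ is a movable class on each model, and it is unchanged by pull-back to a higher model.

By a \emph{bundle over $\KK$} we mean a vector bundle on some model, identified with its pull-backs to higher models. Tensoring its space of rational sections with $\KK$ gives a $\KK$-vector space, which we denote by the same letter. Every $\KK$-subspace is defined over some model, and becomes a subbundle after we resolve the corresponding map to a Grassmann bundle. So subspaces and quotients are again bundles over $\KK$, and the degree of the determinant is additive in exact sequences.

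Let $\mu_{\max}(V)$ be the supremum of the slopes $\deg/\dim$ of nonzero subspaces of $V$. Let $\mu_{\min}(V)=-\mu_{\max}(V^*)$ be the infimum of the slopes of nonzero quotients. A $\KK$-linear map is \emph{regular} if it is a morphism of sheaves on some model.

\begin{lemma}\label{lem:slopes}
Let $V,V'$ be nonzero bundles over $\KK$.
\begin{enumerate}[\normalfont(1)]
\item If there is a regular bijection $V\to V'$, then $\deg V\le\deg V'$. If there is a nonzero regular map $V\to V'$, then $\mu_{\min}(V)\le\mu_{\max}(V')$.
\item Quotients of a trivial bundle have nonnegative degree, and $\mu_{\max}(V)<\infty$.
\item $\mu_{\min}(V\otimes V')\ge\mu_{\min}(V)+\mu_{\min}(V')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take determinants, and then apply the first statement to the map from the coimage to the image. For (2), the determinant of a quotient of a trivial bundle has a nonzero section, and $V$ is a subbundle of a sum of copies of one line bundle.

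For (3), let $Q$ be a torsion free quotient of $V$ on a model. On a higher model it defines a quotient bundle, whose determinant maps nontrivially to the pull-back of $\det Q$. Hence $\mu_{\min}(V)$ is the infimum, over all models on which $V$ is defined, of the usual minimal slopes. Any quotient of $V\otimes V'$ is a quotient bundle on some model, and we apply (A) there.
\end{proof}

Suppose that $\varphi_Y$ is generically an immersion. Restricting derivations to $\CC(Y)$ embeds $\cT$ in the $\KK$-vector space of $T_Y$. This makes $\cT$ a bundle over $\KK$, which we denote by $\cT_Y$. We use the same subscript for its subquotients. If $Y'$ lies over $Y$, the identity $\cT_{Y'}\to\cT_Y$ is regular.

Take a model $Y'$ on which $\cT_Y$ is a subbundle. Away from the indeterminacy set of $\varphi_{Y'}$, the differential $d\varphi_Y$ maps $T_X$ to $\varphi_{Y'}^*\cT_Y$. Its determinant is a section of $K_X\otimes\varphi_{Y'}^*\det\cT_Y$ of norm at most $C|d\varphi_Y|^n$. Lemma~\ref{lem:height} therefore gives the tautological inequality
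\begin{equation}\label{eq:taut}
\deg\cT_Y\ge1.
\end{equation}

\subsection{The positive part of the tangent bundle}

\begin{proposition}\label{prop:fibration}
Let $0<\varepsilon<1/(8n)$, and let $k$ and $\Phi$ be as in Lemma~\ref{lem:embed}. There are a model $Y$, a morphism $\pi\colon Y\to\PP^N$ with $\pi\circ\varphi_Y=\Phi$, and a fibration $f\colon Y\to Z$ of relative dimension $r$, where $1\le r\le n$, with the following properties. Put $H=\pi^*\cO(1)$.
\begin{enumerate}[\normalfont(1)]
\item At a general point of $X$, the image of $d\varphi_Y$ contains $\ker df$.
\item $K_\cF+tH$ is not pseudoeffective when $0<t<(1-7n\varepsilon)/(nk)$.
\item If $r=n$, then $Z$ is a point, $\pi$ is birational onto its image, and this image has degree at most $2\,n!\,(nk/2\varepsilon)^n$ in $\PP^N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Phi=[y_0:\dots:y_N]$ with $y_0=1$ and $y_i\in\KK$. We consider only models on which these functions define a morphism to $\PP^N$, and write $H$ for the pull-back of $\cO(1)$ to any of them. By Lemma~\ref{lem:height},
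\begin{equation}\label{eq:degH}
\deg H\le nk.
\end{equation}

\emph{Step 1: a subspace which is positive on all high models.}
By \eqref{eq:taut}, we can choose $Y_0$ so that $\deg\cT_{Y_0}$ is within $\varepsilon$ of the infimum over all models. When $Y_0$ is replaced by a model over it, the degree of each subquotient of $\cT$ can only drop, by Lemma~\ref{lem:slopes}(1). By additivity it drops by at most $\varepsilon$.

Choose a subspace $F\subset\cT$ for which $\deg F_{Y_0}-6\varepsilon\dim F$ is within $\varepsilon$ of its supremum. Then a $q$-dimensional quotient of $F_{Y_0}$ has degree at least $6\varepsilon q-\varepsilon$, and a $q$-dimensional subspace of $(\cT/F)_{Y_0}$ has degree at most $6\varepsilon q+\varepsilon$. Hence, for every $Y$ over $Y_0$,
\begin{equation}\label{eq:HN}
\mu_{\min}(F_Y)\ge4\varepsilon,\qquad\mu_{\max}\bigl((\cT/F)_{Y_0}\bigr)\le7\varepsilon.
\end{equation}
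The second inequality is vacuous if $F=\cT$. Since $7n\varepsilon<1$, it follows from \eqref{eq:taut} that $r=\dim F\ge1$.

Choose models $Y_1,Y_2,\dots$ such that $Y_{i+1}$ lies over $Y_i$ and $F_i:=F_{Y_i}$ is a subbundle of the pull-back of $T_{Y_i}$ to $Y_{i+1}$. Given a point of a model over $Y_j$, let $\cO_0\subset\cO_1\subset\dots\subset\cO_j$ be the local rings of its images in $Y_0,\dots,Y_j$. For $i<j$, a local section $D$ of $F_i$ on $Y_{i+1}$ is an element of $F$ with
\begin{equation}\label{eq:tower}
D(\cO_i)\subset\cO_{i+1}.
\end{equation}

\emph{Step 2: $F$ is closed under brackets.}
The bracket induces a $\KK$-linear map $F\otimes F\to\cT/F$. On $Y_1$, the annihilator of $F_0$ in the pull-back of $\Omega^1_{Y_0}$ is locally generated by forms $\xi=\sum a_l\,db_l$ with $a_l\in\cO_1$ and $b_l\in\cO_0$. For local sections $D,D'$ of $F_1$, \eqref{eq:tower} gives
\[
\xi([D,D'])=-\sum_l\bigl(Da_l\,D'b_l-D'a_l\,Db_l\bigr)\in\cO_2.
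\]
So the map $F_1\otimes F_1\to(\cT/F)_{Y_0}$ is regular. It vanishes by \eqref{eq:HN} and Lemma~\ref{lem:slopes}, because $8\varepsilon>7\varepsilon$.

\emph{Step 3: counting jets along $F$.}
Let $p_1,\dots,p_M$ be the monomials of degree at most $d$, evaluated at $y=(y_1,\dots,y_N)$. Let $W=\KK^M$ be the trivial bundle. For $a=(a_l)\in W$ and $D_1,\dots,D_j\in F$, put
\[
\langle a;D_1,\dots,D_j\rangle=\sum_la_l\,D_j\cdots D_1p_l.
\]
Let $W_j$ be the subspace on which all such expressions with fewer than $j$ derivations vanish. Thus $W_0=W$, and $W_1$ is defined by $\sum a_lp_l=0$.

For $a\in W_j$, the Leibniz rule and Step 2 show that $\langle a;D_1,\dots,D_j\rangle$ is $\KK$-multilinear and symmetric in the $D_i$. Hence
\begin{equation}\label{eq:ranks}
r_j:=\dim W_j/W_{j+1}\le\dim\operatorname{Sym}^jF^*\le(j+1)^{r-1}.
\end{equation}
The Leibniz rule also gives, for $a\in W_j$ and $g\in\KK$,
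\[
g\,\langle a;D_1,\dots,D_j\rangle=\sum_la_l\,D_j\cdots D_1(gp_l).
\]
Work at a point of a model over $Y_j$ on which $W_j$ and $W_{j+1}$ are subbundles. Choose the index $e$ so that $y_e$ generates $H$ there, and take $g=y_e^{-d}$. Then $gp_l\in\cO_0$. If each $D_i$ is a local section of $F_{i-1}$, then $D_j\cdots D_1(gp_l)\in\cO_j$ by \eqref{eq:tower}. Therefore the injection
\[
W_j/W_{j+1}\longrightarrow(F_0\otimes\dots\otimes F_{j-1})^*\otimes H^d
\]
is regular. By \eqref{eq:degH}, \eqref{eq:HN} and Lemma~\ref{lem:slopes}, its source has degree at most $r_j(dnk-4\varepsilon j)$.

Let $W_\infty=\bigcap_jW_j$. Since $W/W_\infty$ is a quotient of a trivial bundle,
\[
0\le\deg(W/W_\infty)\le\sum_jr_j(dnk-4\varepsilon j).
\]
Put $J=dnk/2\varepsilon$. The coefficient of $r_j$ is at most $dnk$ for all $j$, and is less than $-dnk$ for $j>J$. So $\sum_{j>J}r_j\le\sum_{j\le J}r_j$, and \eqref{eq:ranks} gives
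\begin{equation}\label{eq:hilbert}
\dim W/W_\infty\le2\Bigl(\frac{dnk}{2\varepsilon}+1\Bigr)^r.
\end{equation}

\emph{Step 4: the leaves are algebraic.}
Let $\KK_0\subset\KK$ be the subfield of functions killed by $F$. Differentiating the equations of $W_\infty$ shows that $(Da_l)\in W_\infty$ whenever $(a_l)\in W_\infty$ and $D\in F$. Apply this to a vector of the reduced echelon basis of $W_\infty$. Its derivative has zero pivot entries, and so vanishes. Thus this basis has entries in $\KK_0$.

It follows that $W_\infty$ is spanned by $\KK_0$-linear relations among the $p_l$, and clearly it contains all such relations. So $\dim W/W_\infty$ is the dimension of the $\KK_0$-span of the $p_l$. As \eqref{eq:hilbert} holds for every $d$, the field $\KK_0(y)$ has transcendence degree at most $r$ over $\KK_0$.

The same bound then holds over some finitely generated subfield $\KK_1$ with $\CC\subset\KK_1\subset\KK_0$. Enlarging it, we may assume that $\KK_1$ is algebraically closed in $\KK_1(y)$. Because $\Phi$ is generically an immersion, $F$ injects into the space of $\KK_1$-derivations from $\KK_1(y)$ to $\KK$. So the transcendence degree is exactly $r$, and $F$ is this whole space.

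Realize $\KK_1\subset\KK_1(y)$ by a fibration $f\colon Y\to Z$, with $\pi\colon Y\to\PP^N$ a morphism. By (D), we may take $f$ toroidal. Then $F$ is the subspace of $T_Y$ defined by $\cF=\ker df$, which proves (1). If $r=n$, then $F=\cT$ and $\KK_0=\CC$. In that case \eqref{eq:hilbert} bounds the Hilbert function of $\pi(Y)$, which proves (3).

\emph{Step 5: the degree of $K_\cF$.}
Let $B=f^{-1}(B_Z)$, with its reduced structure. We use the elementary fact that a holomorphic vector field which kills a nonzero holomorphic function is tangent to each component of its zero set. Applied to pull-backs of local equations of $B_Z$, it shows that $\cF$ is the kernel of
\[
T_Y(-\log B)\longrightarrow f^*T_Z(-\log B_Z).
\]
This map is surjective by (D). So $\cF$ is a subbundle of $T_Y(-\log B)$.

Outside an analytic set of codimension at least two, $F$ spans a subbundle $F_X\subset T_X$. Its sections kill all functions pulled back from $Z$. By the same fact, $d\varphi_Y$ maps $F_X$ holomorphically to $\varphi_Y^*T_Y(-\log B)$, and hence to $\varphi_Y^*\cF$. On each member of a finite cover of $Y$, the bundle $\Omega^1_Y(\log B)$ has a frame of forms $dg/g$ with $g\in\CC(Y)$. So the norm of $F_X\to\varphi_Y^*\cF$ is tempered, by Lemma~\ref{lem:field}(3).

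Likewise, $d\varphi_{Y_0}$ maps $T_X/F_X$ to the pull-back of $(\cT/F)_{Y_0}$, with norm at most $C|d\varphi_{Y_0}|$. Both maps are generically isomorphisms. On a sufficiently high model $Y'$, the product of their determinants is a nonzero section of
\[
K_X\otimes\varphi_{Y'}^*\bigl(\det\cF\otimes\det(\cT/F)_{Y_0}\bigr)
\]
with tempered norm. Lemma~\ref{lem:height} and \eqref{eq:HN} give $1\le-\deg K_\cF+7n\varepsilon$. By \eqref{eq:degH}, we have $\deg(K_\cF+tH)<0$ for $t$ as in (2). Since $\deg$ is a movable class, this proves (2).
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:infinite}}\label{sec:proof}

Fix $x\in X$. For $0<\varepsilon<1/(8n)$ and $R>0$, take $k$ and $\Phi$ from Lemma~\ref{lem:embed}, and then $Y$, $f$, $r$ and $H$ from Proposition~\ref{prop:fibration}.

\subsection{The area bounds}

\begin{lemma}\label{lem:curves}
If $t>0$ and $K_\cF+tH$ is not pseudoeffective, then each point of a dense subset of $B_R$ lies on a planar curve $\Gamma$ in $B_R$ with
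\[
\Area(\Gamma)\le\frac{2\pi(r+1)}{(1-\varepsilon)kt}.
\]
\end{lemma}

\begin{proof}
The image of $\varphi_Y$ is Zariski dense. So, by Lemma~\ref{lem:mori} and Baire's theorem, there is a dense set of general points $x'\in B_R$ such that $\varphi_Y(x')$ lies on a rational curve $C$ in a smooth fibre $Y_z$, with $H\cdot C\le(r+1)/t$. By Proposition~\ref{prop:fibration}(1), $\varphi_Y$ maps the germ at $x'$ of the fibre of $f\circ\varphi_Y$ isomorphically onto the germ of $Y_z$. Hence the germ of $C$ lifts to a germ of a curve at $x'$.

It follows that $C'=\pi(C)$ is a rational curve in $\PP^N$, and that $\Phi^{-1}(C')\cap B_R$ has a one-dimensional irreducible component $\Gamma$ through $x'$. Since $\Phi$ is an injective immersion on $B_R$, the normalization of $\Gamma$ embeds in that of $C'$. So $\Gamma$ is planar. By \eqref{eq:embed},
\[
(1-\varepsilon)k\Area(\Gamma)\le\int_{C'}\fs\le2\pi\,H\cdot C.\qedhere
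\]
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:main}]
By Proposition~\ref{prop:fibration}(2), we may apply Lemma~\ref{lem:curves} with $kt=(1-8n\varepsilon)/n$. We obtain planar curves in $B_R$ which pass arbitrarily close to $x$ and satisfy
\begin{equation}\label{eq:area}
\Area(\Gamma)\le\frac{2\pi n(r+1)}{(1-\varepsilon)(1-8n\varepsilon)}.
\end{equation}
Here $r\le n$. Let $\varepsilon\to0$ and $R\to\infty$, and apply Lemma~\ref{lem:limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Suppose that $r=n$. Then \eqref{eq:embed}, the injectivity of $\Phi$ on $B_R$ and Proposition~\ref{prop:fibration}(3) give
\[
(1-\varepsilon)^nk^n\int_{B_R}\omega^n\le(2\pi)^n\cdot2\,n!\,\Bigl(\frac{nk}{2\varepsilon}\Bigr)^n.
\]
The factor $k^n$ cancels, so $\Vol(B_R)\le C(n)\varepsilon^{-n}$. If $X$ has infinite volume, we therefore have $r\le n-1$ as soon as $R$ is large in terms of $\varepsilon$. The theorem follows from \eqref{eq:area} and Lemma~\ref{lem:limit}.
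\end{proof}

\subsection{The equality case}
On $\PP^n$ with the Fubini--Study metric, lines have the least area among curves, and equality holds. It remains to prove the following.

\begin{proposition}
Suppose that every punctured rational curve through $x$ has area at least $a_0=2\pi n(n+1)$. Then $X\cong\PP^n$ and $\omega$ is a multiple of the Fubini--Study metric.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:infinite}, $X$ has finite volume. We first show that $\omega$ is K\"ahler--Einstein.

Let $\varepsilon$ be small. By Lemma~\ref{lem:limit}, we can take $R$ so large that every planar curve in $B_R$ which meets $B_{1/R}$ has area greater than $(1-\varepsilon)a_0$. Then \eqref{eq:area} forces $r=n$. So $K_\cF=K_Y$ and $H$ is big. By Lemma~\ref{lem:curves}, $K_Y+tH$ is pseudoeffective for $kt=1/(n(1-\varepsilon)^2)$. Hence $mK_Y+lH$ has a nonzero section for some positive integers $m,l$ with $l/m\le(1+\varepsilon)t$.

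The tuple $s=(s_0,\dots,s_N)$ defines a map $\Phi^*\cO(1)\to K_X\otimes L$ of norm $|s|$. So our section pulls back to a nonzero section $\tau$ of $K_X^{m+l}\otimes L^l$, which is holomorphic on $X$ by Hartogs' theorem. Its norm is at most $C|d\varphi_Y|^{nm}|s|^l$, and so is tempered. The function $u=(m+l)^{-1}\log|\tau|^2$ satisfies
\[
\ddbar u\ge\ric(\omega)-\frac{kl}{m}\,\omega.
\]
Letting $\varepsilon\to0$, we obtain quasi-plurisubharmonic functions $u_j$ and positive numbers $\delta_j\to0$ such that each $e^{u_j}$ is tempered and
\begin{equation}\label{eq:uj}
\ddbar u_j\ge\ric(\omega)-\frac{1+\delta_j}{n}\,\omega.
\end{equation}
Taking traces gives $\Delta u_j\ge-\delta_j$.

Add constants so that $0$ is a median of $u_j$ on $B_1$, and put $v_j=(u_j+1)^+$. On a complete manifold, $L^2$ harmonic functions are constant. So the spectral theorem gives $\nu_\lambda\to1/\Vol(X)$ in $L^2$ as $\lambda\to0$. For fixed $j$, \eqref{eq:energy} and Fatou's lemma now yield
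\[
\int\frac{|\nabla v_j|^2}{(1+v_j)^{3/2}}\le4\delta_j\Vol(X).
\]
By the Poincar\'e inequality, $(1+v_j)^{1/4}\to2^{1/4}$ in $L^2_{\mathrm{loc}}$. Thus $u_j\to0$ locally in measure, and $v_j^{1/2}$ is bounded in $L^1_{\mathrm{loc}}$.

Since $\Delta v_j\ge-\delta_j$, the mean value inequality with exponent $1/2$ shows that the $u_j$ are locally uniformly bounded above. By the compactness theorem for plurisubharmonic functions, $u_j\to0$ in $L^1_{\mathrm{loc}}$. Passing to the limit in \eqref{eq:uj}, we find $\ric(\omega)\le\omega/n$. As $S(\omega)\ge1$, this means that
\[
\ric(\omega)=\omega/n.
\]

By Myers' theorem $X$ is compact, so it is a Fano manifold. Every rational curve $C$ through $x$ has $-K_X\cdot C=\Area(C)/(2\pi n)\ge n+1$. The rational curves of anticanonical degree at most $n$ sweep out a Zariski closed set. This set misses $x$, and hence misses a general point. By the theorem of Cho--Miyaoka--Shepherd-Barron \cite{CMSB,Keb}, a uniruled projective manifold with this property is $\PP^n$. Finally, by the uniqueness of K\"ahler--Einstein metrics \cite{BM}, $\omega$ is a multiple of the Fubini--Study metric, up to an automorphism.
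\end{proof}

\end{document}
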